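\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{claim}[defn]{Claim}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{fact}[defn]{Fact}
\newtheorem{obs}[defn]{Observation}
\newtheorem{conv}[defn]{Convention}
\newtheorem{ntn}[defn]{Notation}
\newtheorem{qst}[defn]{Question}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\tlf}{\trianglelefteq}
\newcommand{\de}{\mathcal{D}}
\newcommand{\ba}{\mathfrak{B}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\ma}{\mathbf{a}}
\newcommand{\mb}{\mathbf{b}}
\newcommand{\mc}{\mathbf{c}}
\newcommand{\mx}{\mathbf{x}}
\newcommand{\mct}{\mathcal{T}}
\newcommand{\mcj}{\mathcal{J}}
\newcommand{\vp}{\varphi}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\trg}{T_{\mathbf{rg}}}
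\newcommand{\tsp}{T^{\mathrm{sp}}}
\newcommand{\rstr}{\upharpoonright}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Keisler's order detects the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that pseudofinite fields of distinct positive characteristics are incomparable in Keisler's order, as are infinite symplectic spaces over distinct finite prime fields. Each of these theories is strictly above the random graph, and is incomparable with both members of the incomparable pair found by Malliaris and Shelah. In particular there is an infinite antichain of $\aleph_0$-categorical theories in finite languages. The proof builds a regular ultrafilter for each set of primes and determines exactly which simple rank one theories it saturates.
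\end{abstract}

\maketitle

The first ZFC proof that Keisler's order is not linear is due to Malliaris and Shelah \cite{MSex}. They built simple theories $T_f$ which are strictly above the random graph and incomparable with the generic hypergraphs $T_{k+1,k}$. They later generalized $T_f$ to a family $T_{\mathfrak m}$, used it to embed $\mathcal P(\omega)/\mathrm{fin}$ in the order \cite{MSnot}, and showed that its members are incomparable with the hypergraphs $T_{n,k}$ \cite{MSba}. In each of these incomparable pairs, algebraic closure is trivial, and at least one theory was designed for the purpose and has continuum many types over the empty set. To our knowledge, it has remained open whether incomparability occurs among $\aleph_0$-categorical theories, or among the simple theories which come from algebra.

Here we show that it occurs in both places. Let $\tsp_p$ be the theory of an infinite vector space over $\FF_p$ with a nondegenerate alternating bilinear form.

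\begin{mainthm}
For every nonempty set $S$ of primes there is a regular ultrafilter on $(2^{\aleph_0})^+$ which saturates $\tsp_p$ if and only if $p\notin S$, saturates a pseudofinite field if and only if its characteristic is not in $S$, and saturates every simple rank one theory with trivial algebraic closure.

For each prime $p$, let $T^p$ be either $\tsp_p$ or the theory of a pseudofinite field of characteristic $p$. Then the $T^p$ are pairwise incomparable, they are strictly above the random graph, and each is incomparable with every $T_f$ and every $T_{n,k}$.
\end{mainthm}

Thus none of the new classes lies below any of the continuum many classes of \cite{MSnot}. It also follows that every finite partial order is realized by $\aleph_0$-categorical theories in finite languages, and that there are continuum many incomparable theories with only countably many types. Two appendices complete the picture. The first shows that pseudofinite fields of characteristic zero are equivalent to the random graph. The second shows that the $T_{n,k}$ form a chain, which answers \cite[Question 8.3]{MSba}.

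The separations in \cite{MSex,MSnot,MSba} come from properties of a Boolean algebra, such as chain conditions, which prevent every ultrafilter on it from saturating some theory. Our Boolean algebra is the same for all $S$. What varies is an ideal, defined from the Ramsey theorem for vector spaces, which the ultrafilter has to avoid. We use three ideas of Malliaris and Shelah. One is separation of variables \cite{MSdiv}. Another is inconsistency along generalized indiscernibles, which they call shearing and apply to the interpretability order \cite{MSsep,MSshear}; the failure of our Definition \ref{d:tame} is a finite form of this. The third is the coloring of small types at a successor cardinal \cite{MSopt}, which we adapt in Claim \ref{c:color}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Notation and preliminaries}

\begin{conv}
Theories are complete and countable and have infinite models. The letter $x$ is a single variable, and $p,q,\ell$ are primes. A formula with parameters is \emph{infinite} if it has infinitely many solutions. Forcing is used only to compute Boolean values, written $\|\cdot\|$.
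\end{conv}

\begin{defn}[Keisler \cite{Ke}]
A regular ultrafilter $\de$ on $\lambda$ is \emph{good for} $T$, or \emph{saturates} $T$, if $M^\lambda/\de$ is $\lambda^+$-saturated for $M\models T$. This does not depend on $M$. We write $T_1\tlf T_2$ if every regular ultrafilter which is good for $T_2$ is good for $T_1$.
\end{defn}

The theory $\trg$ of the random graph is $\tlf$-below every unstable theory \cite{Ma}.

We say $T$ has \emph{rank one} if it is supersimple of SU-rank one and eliminates $\exists^\infty$. Then $\acl$ is a pregeometry, and forking independence is independence in that pregeometry. The independence theorem takes the following form.

\begin{fact}[\cite{KP}]\label{f:ind}
Let $T$ have rank one, and let $B_1,\dots,B_m$ be independent over $A$. Suppose the elements $c_i\notin\acl(AB_i)$ all have the same Lascar strong type over $A$. Then some $c\notin\acl(AB_1\dots B_m)$ of that Lascar strong type satisfies $c\equiv_{AB_i}c_i$ for all $i$. Over a model, Lascar strong types coincide with types.
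\end{fact}

All our examples are unstable of rank one. The theories $\trg$, $T_f$, $T_{\mathfrak m}$ and $T_{n,k}$ have \emph{trivial algebraic closure}, meaning $\acl(A)=A$ \cite{Hr,MSex,MSnot}. Here $T_{n,k}$, for $n>k\geq2$, is the generic $(k+1)$-uniform hypergraph with no clique on $n+1$ vertices. The definitions of $T_f$ and $T_{\mathfrak m}$ will not be needed.

The theory $\tsp_p$ has the finite language consisting of $+$, $0$ and a relation for each value of the form. It is $\aleph_0$-categorical, eliminates quantifiers, and its algebraic closure is linear span \cite{CH}. The nonalgebraic $1$-types over a model $M$ correspond to the elements of $\Hom(M,\FF_p)$.

Pseudofinite fields have rank one by \cite{CDM,Hr}. We use the standard description of their types.

\begin{fact}[\cite{Ax,Ki}; see also \cite{FJ}]\label{f:psf}
Let $F$ be a pseudofinite field, $\Omega=F^{\mathrm{alg}}$, and let $\Gamma$ be the absolute Galois group of $\Omega(x)$. There is a continuous surjection $\gamma\mapsto\pp_\gamma$ from $\Gamma$ onto the space of nonalgebraic $1$-types over $F$. For each $\vp(x,\bar y)$ there is $m$ such that, for every $\bar b$ from $F$, whether $\vp(x,\bar b)\in\pp_\gamma$ depends only on the action of $\gamma$ on the roots $z$ of a nonzero polynomial $Q_{\bar b}\in F[x,z]$ of total degree at most $m$.
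\end{fact}

Explicitly, fix an automorphism $\sigma$ of $F(x)^{\mathrm{alg}}$ over $F(x)$ which restricts to a topological generator of $\operatorname{Gal}(\Omega/F)$. Then $\pp_\gamma$ is the type of $x$ in an elementary extension of $F$ whose intersection with $F(x)^{\mathrm{alg}}$ is the fixed field of $\sigma\gamma$. The bound holds because every formula is equivalent to a Boolean combination of formulas $\exists z\,(P(z,x,\bar y)=0)$.

We turn to ultrafilters. Recall that a filter on $\lambda$ is \emph{good} if every monotone map from $[\lambda]^{<\aleph_0}$ into it has a multiplicative refinement.

\begin{fact}[{\cite[Existence theorem]{MSdiv}}]\label{f:exist}
Let $\ba$ be a complete Boolean algebra of size at most $2^\lambda$ with the $\lambda^+$-c.c. There is a surjective homomorphism $\jj:\mathcal P(\lambda)\to\ba$ such that $\de_0=\jj^{-1}(1)$ is a regular good filter.
\end{fact}

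We fix such a $\jj$ for each $\ba$. If $\de_*$ is an ultrafilter on $\ba$, then $\de=\jj^{-1}(\de_*)$ is a regular ultrafilter on $\lambda$, said to be \emph{built from} $\de_*$.

\begin{defn}
Let $T$ have rank one. A \emph{problem} for $T$ in $\ba$ consists of formulas $\vp_i(x,\bar y_i)$, $i<\lambda$, and a homomorphism $h$ into $\ba$ from the algebra of formulas in the variables $\bar y_i$ $(i<\lambda)$ modulo $T$. For finite $u\subseteq\lambda$ put
\[ \mb_u=h\Big(\exists^\infty x\bigwedge_{i\in u}\vp_i(x,\bar y_i)\Big). \]
A \emph{refinement} is a sequence $\langle\mb'_i:i<\lambda\rangle$ such that $\mb'_u:=\bigcap_{i\in u}\mb'_i\leq\mb_u$ for all $u$.
\end{defn}

Both ultrafilters of the paper come from the next claim, whose proof is the usual argument for separation of variables.

\begin{claim}\label{c:build}
Let $\ba$ be as in Fact \ref{f:exist} and be the union of an increasing chain of subalgebras $\langle\ba_\zeta:\zeta<2^\lambda\rangle$. Let $\mcj$ be a proper ideal of $\ba$ and $\mathbf K$ a class of rank one theories. Suppose that, for each $\zeta$, every problem in $\ba_\zeta$ for a member of $\mathbf K$ has a refinement in $\ba_{\zeta+1}$ such that
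\begin{equation}\label{e:step}
\ma\in\ba_\zeta\setminus\mcj\ \text{ and }\ \ma\leq\mb_u\quad\text{imply}\quad\ma\cap\mb'_u\notin\mcj.
\end{equation}
Then there is an ultrafilter $\de_*$ on $\ba$, disjoint from $\mcj$, such that the ultrafilter built from it is good for every member of $\mathbf K$.
\end{claim}

\begin{proof}
Up to renaming of symbols there are at most $2^\lambda$ problems. Each lies in some $\ba_\zeta$, since $\operatorname{cf}(2^\lambda)>\lambda$. List them in order type $2^\lambda$ with cofinal repetitions. A filter on a subalgebra which is disjoint from $\mcj$ extends to an ultrafilter on that subalgebra disjoint from $\mcj$. So we may choose an increasing chain of ultrafilters $\de^\zeta$ on $\ba_\zeta$ disjoint from $\mcj$. If the $\zeta$th problem lies in $\ba_\zeta$ and all its $\mb_u$ belong to $\de^\zeta$, then (\ref{e:step}) allows us to put all the $\mb'_i$ into $\de^{\zeta+1}$, and we do so. Let $\de_*$ be the union.

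Let $M\models T\in\mathbf K$, and let $\{\vp_i(x,\bar a_i):i<\lambda\}$ be a nonalgebraic type in $M^\lambda/\de$. Define a problem by sending a formula to the $\jj$-image of the set of $t<\lambda$ at which it holds of the $\bar a_i[t]$. Let $B_u$ be the set of $t$ for which $\bigwedge_{i\in u}\vp_i(x,\bar a_i[t])$ is infinite. Then $\mb_u=\jj(B_u)\in\de_*$, so there is a refinement in $\de_*$. Choose $Y_i$ with $\jj(Y_i)=\mb'_i$. The sets
\[ C_u=\Big\{t:\text{ for all }v\subseteq u,\text{ if }t\in\bigcap_{i\in v}Y_i\text{ then }t\in B_v\Big\} \]
form a monotone family in $\de_0$. By goodness and regularity there are $C'_i\in\de_0$, with each $t$ in only finitely many of them, such that $\bigcap_{i\in u}C'_i\subseteq C_u$. At each $t$, choose a common solution of the finitely many $\vp_i(x,\bar a_i[t])$ with $t\in Y_i\cap C'_i$. This realizes the type.
\end{proof}

Our last preliminaries are combinatorial. Fix a prime $q$. A \emph{point} is a one-dimensional subspace of an $\FF_q$-vector space, and a \emph{$d$-space} is the set of points of a $d$-dimensional subspace. Always $d\geq1$.

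\begin{fact}[Graham, Leeb and Rothschild \cite{GLR}]\label{f:glr}
For all $e\leq d$ and $c$ there is $n$ such that, whenever the $e$-spaces in an $n$-space are colored with $c$ colors, there is a $d$-space all of whose $e$-spaces have the same color.
\end{fact}

\begin{ntn}\label{n:space}
Consider the $\FF_q$-space with basis $\langle e_j:j\in\mathbb Q\rangle$. The \emph{pivot} of a nonzero vector is the largest index in its support. Let $\PP_q$ be the countable set of vectors with coefficient $1$ at the pivot. We identify $\PP_q$ with the set of points.

A finite sequence from $\PP_q$ is \emph{reduced} if its pivots increase and each term has coefficient $0$ at the pivots of the others. Every finite-dimensional subspace has a unique reduced basis. An isomorphism between two such subspaces is \emph{canonical} if it matches their reduced bases.

A family of tuples $\langle\bar b_v:v\in\PP_q\rangle$ in a structure is \emph{indiscernible} if $\langle\bar b_v:v\in W\rangle$ and $\langle\bar b_{\iota v}:v\in W\rangle$ have the same type whenever $\iota$ is canonical and $W$ is the set of points of its domain.
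\end{ntn}

Canonical maps take reduced sequences to reduced sequences, so they are closed under restriction and composition. We obtain indiscernibles from the Ramsey property in the standard way (compare \cite{Sc}).

\begin{obs}\label{o:extract}
Suppose a structure contains, for every $n$, a family of tuples indexed by an $n$-space which satisfies a given first-order condition at each point, and a given first-order condition (symmetric in the tuples) on each $d$-space. Then some elementary extension contains an indiscernible family satisfying the same conditions.
\end{obs}

\begin{proof}
Finitely many of the requirements involve only finitely many formulas and the points of a finite-dimensional subspace $U$. Take a family indexed by a very large $n$-space in $\PP_q$. Color each subspace of dimension at most $\dim U$ by the truth values of these formulas on its tuples, listed by means of its reduced basis. Apply Fact \ref{f:glr} once for each dimension, and map $U$ canonically onto a homogeneous subspace. Compactness finishes the proof.
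\end{proof}

\section{Construction}

In this section we define a property of theories for each prime, and then an ideal designed to test it.

\begin{defn}\label{d:tame}
A rank one theory is \emph{$q$-tame} if for every $\vp(x,\bar y)$ and $d$ there is $n$ with the following property. Whenever the points $v$ of an $n$-space over $\FF_q$ are assigned infinite formulas $\vp(x,\bar b_v)$, it contains a $d$-space $W$ such that $\bigwedge_{v\in W}\vp(x,\bar b_v)$ is infinite.
\end{defn}

\begin{obs}\label{o:nottame}
Neither $\tsp_q$ nor a pseudofinite field of characteristic $q$ is $q$-tame.
\end{obs}

\begin{proof}
In either case a model is an infinite $\FF_q$-vector space. Let $b_v$ be a nonzero vector on the point $v$. For $\tsp_q$ use the formula $\langle x,y\rangle\neq0$. For a field $F$ use $xy\notin\wp F$, where $\wp F=\{z^q-z:z\in F\}$ is an additive subgroup of index $q$. Each instance $\vp(x,b_v)$ is infinite. No $2$-space has a common solution, because a linear map $\FF_q^2\to\FF_q$ has nonzero kernel.
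\end{proof}

\begin{ntn}\label{n:ba}
Until the end of \S\ref{s:sat}, fix a nonempty set $S$ of primes, and let $\mu=2^{\aleph_0}$, $\lambda=\mu^+$. Choose $q_\alpha\in S$ for $\alpha<\lambda$ so that each member of $S$ occurs $\lambda$ times. Let $\Xi=\{\xi_\zeta:\zeta<2^\lambda\}$ be a set disjoint from $\lambda$.

A \emph{condition} is a countable partial function $f$ on $\Xi\cup\lambda$ with $f(\xi)\in\mu$ for $\xi\in\Xi$ and $f(\alpha)\in\PP_{q_\alpha}$ for $\alpha<\lambda$. Write $f\rstr\alpha$ for its restriction to $\Xi\cup\alpha$. Let $\ba$ be the completion of the partial order of conditions, and $\mx_f\in\ba$ the element given by $f$. We write $\mx_{\alpha,v}$ or $\mx_{\xi,\epsilon}$ when $f$ is a single pair. Let $\ba_\zeta$ be the complete subalgebra generated by the coordinates in $\lambda\cup\{\xi_{\zeta'}:\zeta'<\zeta\}$.
\end{ntn}

The order of conditions is countably closed. Since $\mu^{\aleph_0}=\mu$, the $\Delta$-system lemma gives the $\lambda$-c.c. Hence each element of $\ba$ depends on at most $\mu$ coordinates, $|\ba|=2^\lambda$, and $\ba=\bigcup_\zeta\ba_\zeta$.

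\begin{defn}\label{d:tree}
For finite $s\subseteq\lambda$ we define \emph{$(s,d)$-trees} by induction on $|s|$. An $(\emptyset,d)$-tree is a set consisting of one condition. If $\alpha=\min s$, an $(s,d)$-tree is a set $\mct=\bigcup_{v\in W}\mct_v$, where:
\begin{enumerate}
\item $W\subseteq\PP_{q_\alpha}$ is a $d$-space, and each $\mct_v$ is an $(s\setminus\{\alpha\},d)$-tree;
\item $f(\alpha)=v$ for all $f\in\mct_v$;
\item $f\rstr\alpha$ is the same for all $f\in\mct$.
\end{enumerate}
The tree is \emph{below} $\ma\in\ba$ if $\mx_f\leq\ma$ for all $f\in\mct$. We call $\ma$ \emph{large} if for all $s$ and $d$ there is an $(s,d)$-tree below it. Let $\mcj_S$ be the set of elements which are not large.
\end{defn}

Note that all members of a tree agree on $\Xi$. Realizations of types will be read off from the coordinates in $\Xi$, so one choice there will have to serve a whole tree. This is what tameness permits.

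\begin{claim}\label{c:tree}\hfill
\begin{enumerate}
\item[(a)] If $s\subseteq s'$ and $d\leq d'$, every $(s',d')$-tree contains an $(s,d)$-tree.
\item[(b)] For all $s,d$ there is $n$ such that every $2$-colored $(s,n)$-tree contains a monochromatic $(s,d)$-tree.
\item[(c)] If $f$ belongs to an $(s,d)$-tree and $f'\supseteq f$, then the other members can be extended so that, with $f'$, they again form an $(s,d)$-tree. Only coordinates of $f'$ need be added.
\item[(d)] The memberwise union of an increasing $\omega$-sequence of $(s,d)$-trees is an $(s,d)$-tree.
\item[(e)] $\mcj_S$ is a proper ideal.
\end{enumerate}
\end{claim}

\begin{proof}
Parts (a)--(c) are inductions on the number of levels. For (a), keep a single $\mct_v$ if $\min s'\notin s$, and a $d$-space of them otherwise. For (b), make each $\mct_v$ monochromatic and apply Fact \ref{f:glr} to points. For (c), let $\alpha=\min s$ and $f\in\mct_v$. Extend $\mct_v$ by induction, after which all its members restrict to $f'\rstr\alpha$. Then add $f'\rstr\alpha$ to each member of the other $\mct_w$. Part (d) is immediate.

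For (e), clearly $1$ is large, $0$ is not, and $\mcj_S$ is closed downward. Suppose $\ma,\mb\in\mcj_S$. By (a), a single pair $(s,d)$ witnesses this for both. Take $n$ as in (b). If there were an $(s,n)$-tree below $\ma\cup\mb$, by (c) we could extend its members one at a time until each was below $\ma$ or below $\mb$. Then (b) would give a contradiction.
\end{proof}

\section{A non-saturation result for theories which are not tame}

\begin{lemma}\label{l:nonsat}
Let $\de$ be built from an ultrafilter $\de_*$ on $\ba$ disjoint from $\mcj_S$. If $T$ has rank one and is not $q$-tame for some $q\in S$, then $\de$ is not good for $T$.
\end{lemma}

\begin{proof}
By Observation \ref{o:extract} there are $\vp$, $d$, $m<\omega$, and a family $\langle\bar b_v:v\in\PP_q\rangle$ in some $M\models T$, such that each $\vp(x,\bar b_v)$ is infinite and each $d$-space has at most $m$ common solutions. For $\alpha$ with $q_\alpha=q$, lift the countable maximal antichain $\langle\mx_{\alpha,v}:v\in\PP_q\rangle$ to a partition $\langle Z_{\alpha,v}:v\in\PP_q\rangle$ of the index set, with $\jj(Z_{\alpha,v})=\mx_{\alpha,v}$. (Make the lifts disjoint; what is left over has image $0$ and can be added to any piece.) Define $\bar a_\alpha$ in $M^*=M^\lambda/\de$ by $\bar a_\alpha[t]=\bar b_v$ for $t\in Z_{\alpha,v}$. Each $\vp(x,\bar a_\alpha)$ is infinite.

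First we find $X$ of size $\lambda$ such that $\{\vp(x,\bar a_\alpha):\alpha\in X\}$ is a nonalgebraic type. Let $r$ be least such that, for some finite $A\subseteq M^*$, the set $X_0$ of $\alpha$ with $\dim(\bar a_\alpha/A)\leq r$ has size $\lambda$. Take a countable $M_0\preceq M^*$ containing $A$. If $M_0\subseteq B\subseteq M^*$ and $|B|<\lambda$, then all but fewer than $\lambda$ of the $\alpha\in X_0$ satisfy $\dim(\bar a_\alpha/B)=r$, by minimality of $r$ and regularity of $\lambda$. So we can recursively choose $\lambda$ of the $\bar a_\alpha$ which are independent over $M_0$. As $\lambda>2^{\aleph_0}$, we may assume they have the same type over $M_0$. Fact \ref{f:ind} shows that their indices form a set $X$ as required.

If $M^*$ were $\lambda^+$-saturated, this type would have distinct realizations $c_0,\dots,c_m$. Let $C_v$ be the set of $t$ such that $c_0[t],\dots,c_m[t]$ are distinct solutions of $\vp(x,\bar b_v)$, and let $\mc_v=\jj(C_v)$. Then
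\begin{equation}\label{e:zero}
\bigcap_{v\in W}\mc_v=0\quad\text{for every $d$-space }W.
\end{equation}
Together the $\mc_v$ depend on at most $\mu$ coordinates. Choose $\alpha\in X$ so that these coordinates all lie in $\Xi\cup\alpha$. The set $Y=\bigcup_v(Z_{\alpha,v}\cap C_v)$ is in $\de$, so $\jj(Y)$ is large. Take an $(\{\alpha\},d)$-tree $\{f_v:v\in W\}$ below it. Then $\mx_{f_v}\leq\jj(Y)\cap\mx_{\alpha,v}\leq\mc_v$, and by the choice of $\alpha$ already $\mx_{f_v\rstr\alpha}\leq\mc_v$. But $f_v\rstr\alpha$ does not depend on $v$. This contradicts (\ref{e:zero}).
\end{proof}

\section{Forms and fields are tame outside their characteristic}

In this section $q$ is a fixed prime. We begin with some canonical maps which will be used repeatedly. Let $Y\subseteq\PP_q$ be finite. Call $j\in\mathbb Q$ \emph{low} for $Y$ if it is below the supports of all members of $Y$. If $j$ is low and $\psi$ is a linear functional on the span of $Y$, then
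\begin{equation}\label{e:shift}
v\mapsto v+\psi(v)e_j
\end{equation}
is canonical and preserves pivots.

Call a pair $(v,w)$ a \emph{step} if $(w-v,v)$ is reduced. Any step is taken to any other by a canonical map. If $j<j'$ are low for $v$, then $(v,v+e_j)$ and $(v+e_j,v+e_{j'})$ are steps. If $v$ has pivot $t$, then $(v,e_t+e_j)$ is a step for all $j<t$ close enough to $t$. This gives:

\begin{obs}\label{o:pivot}
In an indiscernible family, if a definable equivalence relation holds between $\bar b_v$ and $\bar b_w$ for one step $(v,w)$, then it holds whenever $v$ and $w$ have the same pivot.
\end{obs}

The characteristic enters through a division by $q$.

\begin{claim}\label{c:average}
Let $Y\subseteq\PP_q$ be finite with span $U$, and let $E$ be an abelian group without $q$-torsion. Suppose the functions $h_v:\FF_q\to E$, $v\in Y$, satisfy $\sum_{v\in Y}h_v(\psi(v))=0$ for every linear $\psi:U\to\FF_q$. Then each $h_v$ is constant.
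\end{claim}

\begin{proof}
Fix $v\in Y$ and $c\in\FF_q$, and add up the equations for all $\psi$ with $\psi(v)=c$. Any $w\neq v$ in $Y$ is linearly independent of $v$, so $\psi(w)$ takes each value $q^{\dim U-2}$ times. Thus the contribution of $w$ does not depend on $c$. Hence neither does $q^{\dim U-1}h_v(c)$.
\end{proof}

\begin{claim}\label{c:linear}
Let $\langle\bar b_v:v\in\PP_q\rangle$ be an indiscernible family in an $\FF_\ell$-vector space, $\ell\neq q$. Suppose $\sum_{v\in Y}\chi_v(\bar b_v)=0$, where $Y$ is finite and the $\chi_v$ are linear forms with coefficients in $\FF_\ell$.
\begin{enumerate}
\item[(a)] For each $v\in Y$, the vector $\chi_v(\bar b_u)$ depends only on the pivot of $u\in\PP_q$.
\item[(b)] If $\chi^t$ is the sum of the $\chi_v$ with $v$ of pivot $t$, then $\chi^t(\bar b_u)$ does not depend on $u\in\PP_q$.
\end{enumerate}
\end{claim}

\begin{proof}
Take $j$ low for $Y$. Since the maps (\ref{e:shift}) are canonical, Claim \ref{c:average} applies to $h_v(c)=\chi_v(\bar b_{v+ce_j})$. So $\chi_v(\bar b_v)=\chi_v(\bar b_{v+e_j})$, and Observation \ref{o:pivot} gives (a).

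By (a), the relation reads $\sum_t\chi^t(\bar b_{e_t})=0$. It remains true when one $e_t$ is replaced by $e_{t'}$ with $t'$ slightly larger. Thus $\chi^t(\bar b_{e_t})=\chi^t(\bar b_{e_{t'}})$. Indiscernibility and (a) now give (b).
\end{proof}

The claim applies to an indiscernible family in any structure, if we regard the elements as basis vectors of a free $\FF_\ell$-space. In particular:
\begin{equation}\label{e:equal}
\parbox{0.8\textwidth}{if the $i$th entry of $\bar b_v$ occurs in $\bar b_w$ for some $w\neq v$, then the $i$th entry of $\bar b_u$ depends only on the pivot of $u$.}
\end{equation}

\begin{lemma}\label{l:lintame}
Every rank one theory with trivial algebraic closure is $q$-tame. So is $\tsp_p$ for $p\neq q$.
\end{lemma}

\begin{proof}
In both cases independence is linear independence over a field $\FF_\ell$, $\ell\neq q$. For trivial closure we use the free vector space on the model. Suppose tameness fails for $\vp$ and $d$. Take an indiscernible family such that every $\vp(x,\bar b_v)$ is infinite and no $d$-space has infinitely many common solutions.

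Let $W$ be the $d$-space spanned by $e_1,\dots,e_d$. For $t=1,\dots,d$, let $W_t$ be the set of its members with pivot $t$, and put
\[ B_t=\bigcup_{v\in W_t}\bar b_v,\qquad A=\bar b_{e_{d+1}},\qquad A_t=A\cup\bar b_{e_t+e_{t-1/2}}. \]
By Claim \ref{c:linear}(a), if a sum $\sum_{v\in W_t}\chi_v(\bar b_v)$ lies in the span of $A_t$, then so does each term. Hence the $\bar b_v$, $v\in W_t$, are independent over $A_t$. By (a) and (b), if $\sum_{v\in W}\chi_v(\bar b_v)$ lies in the span of $A$, then so does the subsum over each $W_t$. Hence $B_1,\dots,B_d$ are independent over $A$.

For $v\in W$, the tuple $\bar b_v$ followed by $\langle\bar b_{e_j}:d<j\leq d+1\rangle$ is an indiscernible sequence. So these $\bar b_v$ have the same Lascar strong type over $A$. For $v\in W_t$, the tuple $\bar b_v$ followed by $\langle\bar b_{e_t+e_j}:t-1<j\leq t-1/2\rangle$ is an indiscernible sequence over $A$. Indeed, for any subsequence with indices $u_0,\dots,u_m$, the sequence $(u_1-u_0,\dots,u_m-u_0,u_0,e_{d+1})$ is reduced. So these $\bar b_v$ have the same Lascar strong type over $A_t$.

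We may therefore choose solutions $c_t\notin\acl(A_t\bar b_{e_t})$ of $\vp(x,\bar b_{e_t})$ which all have the same Lascar strong type over $A$. For each $v\in W_t$, the formula $\vp(x,\bar b_v)$ then has a solution outside $\acl(A_t\bar b_v)$ with the Lascar strong type of $c_t$ over $A_t$. By Fact \ref{f:ind} over $A_t$, these formulas have a common solution of that Lascar strong type outside $\acl(A_tB_t)$. By Fact \ref{f:ind} over $A$, all the $\vp(x,\bar b_v)$, $v\in W$, have a common solution outside $\acl(B_1\dots B_d)$. This is a contradiction.
\end{proof}

For fields we run a similar argument on Galois groups.

\begin{lemma}\label{l:fieldtame}
A pseudofinite field $F$ of characteristic different from $q$ is $q$-tame.
\end{lemma}

\begin{proof}
Suppose tameness fails for $\vp$ and $d$. We use the notation of Fact \ref{f:psf}.

\step{Step 1: reduction to group theory.}
For each infinite $\vp(x,\bar b)$, the action on the roots of $Q_{\bar b}$ gives a surjection $\pi:\Gamma\to G$ with $|G|\leq m!$, and an element $g\in G$, such that $\pi(\gamma)=g$ implies $\vp(x,\bar b)\in\pp_\gamma$. There are finitely many pairs $(G,g)$ up to isomorphism. By Fact \ref{f:glr} we can fix one for which there are families of such surjections $\pi_v$, indexed by arbitrarily large spaces, satisfying:
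\begin{equation}\label{e:bad}
\text{there is no $d$-space $W$ and $\gamma\in\Gamma$ with $\pi_v(\gamma)=g$ for all $v\in W$.}
\end{equation}

Let $\Pi$ be the set of surjections $\Gamma\to G$ which factor through the action on the roots of a nonzero polynomial in $\Omega[x,z]$ of degree at most $m$. Let $L=\Omega\cup\{\infty\}$, and for $\beta\in L$ let $I_\beta\subseteq\Gamma$ be the union of the inertia groups over $\beta$. Suppose a subgroup $\Gamma'$ contains the common kernel of $k$ members of $\Pi$. The corresponding cover of the line has degree and genus bounded in terms of $k$ and $m$, by Castelnuovo's inequality. This has two consequences.
\begin{enumerate}
\item[(i)] There is $m'$ such that each $\pi\in\Pi$ is trivial on $I_\beta$ for all but at most $m'$ points $\beta$.
\item[(ii)] Let $\Gamma'$ be as above and let $B\subseteq L$ have size at most $m'$. Consider the homomorphisms $\Gamma'\to\ZZ/q$ which factor through a member of $\Pi$ and vanish on $I_\beta\cap\Gamma'$ for all $\beta\notin B$. Their number is bounded in terms of $k$ and $m$.
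\end{enumerate}
Here (i) follows from the Riemann--Hurwitz formula. For (ii), since $q$ is not the characteristic, Kummer theory shows that the fundamental group of a curve of genus $\mathrm g$ with $r$ punctures has at most $q^{2\mathrm g+r}$ continuous homomorphisms to $\ZZ/q$.

With their bounds, (i) and (ii) are first-order statements about the structure with sorts $\Gamma,\Pi,L,G$, the group laws, the evaluation map, the relation $\gamma\in I_\beta$, and names for the elements of $G$. By Observation \ref{o:extract}, after passing to an elementary extension of this structure, we have an indiscernible family $\langle(\pi_v,\bar\beta_v):v\in\PP_q\rangle$ satisfying (\ref{e:bad}). Here $\bar\beta_v\in L^{m'}$ includes every $\beta$ such that $\pi_v$ is nontrivial on $I_\beta$. From now on $\Gamma$ is an abstract group. Put $H_v=\ker\pi_v$.

\step{Step 2: the quotient determined by the pivot.}
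For a step $(v,w)$ let $N=\pi_v(H_w)$ and $N'=\pi_w(H_v)$. These are normal subgroups of $G$, and $\pi_v^{-1}(N)=H_vH_w=\pi_w^{-1}(N')$. So there is an isomorphism $\theta:G/N\to G/N'$ with $\theta(\pi_v(\gamma)N)=\pi_w(\gamma)N'$. By indiscernibility, $N,N',\theta$ do not depend on the step. Take $v_1,v_2,v_3$ such that $(v_a,v_b)$ is a step whenever $a<b$. Then
\[ \pi_{v_2}^{-1}(N')=\pi_{v_1}^{-1}(N)=\pi_{v_3}^{-1}(N')=\pi_{v_2}^{-1}(N), \]
so $N=N'$. Moreover $\pi_{v_2}$ and $\pi_{v_3}$ both agree with $\theta\pi_{v_1}$ modulo $N$. By Observation \ref{o:pivot},
\begin{equation}\label{e:modN}
\text{$\pi_v$ modulo $N$ depends only on the pivot of $v$.}
\end{equation}
We also have, for every $v$ and every subgroup $\Delta\leq\Gamma$ of finite index,
\begin{equation}\label{e:generic}
\pi_{v+e_j}(\Delta)\supseteq N\quad\text{for all but finitely many low }j.
\end{equation}
Indeed, only finitely many subgroups contain $\Delta$. So for all but finitely many low $j$ there is a low $j'\neq j$ with $\Delta H_{v+e_j}=\Delta H_{v+e_{j'}}$, and then $\pi_{v+e_j}(\Delta)\supseteq\pi_{v+e_j}(H_{v+e_{j'}})=N$.

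\step{Step 3: independence above that quotient.}
Let $W$ be any $d$-space and let $\Gamma_W=\bigcap_{v\in W}\pi_v^{-1}(N)$. We show that the map $\Gamma_W\to N^W$ is onto. Below, ``low'' means low for $W$. By (\ref{e:modN}), moving $W$ by a map (\ref{e:shift}) does not change $\Gamma_W$. By indiscernibility, it does not change the image of $\Gamma_W$ in $N^W$ either. With (\ref{e:generic}), this already gives $\pi_v(\Gamma_W)=N$ for each $v\in W$.

Suppose $Y\subseteq W$ is minimal such that $\Gamma_W\to N^Y$ is not onto, and fix $v\in Y$. The image is a proper subdirect product of $N$ and $N^{Y\setminus\{v\}}$. By Goursat's lemma there are a simple group $Q$ and surjections $\chi:N\to Q$ and $\chi':N^{Y\setminus\{v\}}\to Q$ such that
\begin{equation}\label{e:relation}
\chi(\pi_v(\gamma))=\chi'\big(\langle\pi_w(\gamma):w\in Y\setminus\{v\}\rangle\big)\qquad(\gamma\in\Gamma_W).
\end{equation}
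This identity persists when the indices are moved by a map (\ref{e:shift}). For low $j$ let $\kappa_j$ be the restriction of $\chi\circ\pi_{v+e_j}$ to $\Gamma_W$. We claim that there are only finitely many distinct $\kappa_j$.

Suppose $Q$ is nonabelian. The images under $\chi'$ of the factors are commuting normal subgroups of $Q$, so $\chi'$ depends on a single coordinate $w$. Choose $\psi$ with $\psi(v)=1$ and $\psi(w)=0$. Then (\ref{e:relation}) shows that $\kappa_j=\chi\circ\pi_v$ on $\Gamma_W$ for every low $j$.

Otherwise $Q=\ZZ/\ell$, and (\ref{e:relation}) has the form $\sum_{w\in Y}\chi_w\circ\pi_w=0$ on $\Gamma_W$, with $\chi_v=\chi$. If $\ell\neq q$, apply Claim \ref{c:average} in $\Hom(\Gamma_W,\ZZ/\ell)$ to $h_w(c)=\chi_w\circ\pi_{w+ce_j}$. Again $\kappa_j=\chi\circ\pi_v$.

Finally let $\ell=q$. Choose $\psi$ with $\psi(v)=1$ and write $w'=w+\psi(w)e_j$. Let $\beta\in L$ be a point not occurring in $\bar\beta_v$. If $\beta$ does not occur in $\bar\beta_{v'}$, then $\kappa_j$ vanishes on $I_\beta\cap\Gamma_W$. If it does, then it occurs at an entry which is not determined by the pivot. By (\ref{e:equal}) it occurs in no $\bar\beta_{w'}$ with $w\neq v$. All the other terms of $\sum_w\chi_w\circ\pi_{w'}=0$ then vanish on $I_\beta\cap\Gamma_W$, and so does $\kappa_j$. Now (ii), with $B$ the set of entries of $\bar\beta_v$, proves the claim.

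So infinitely many $\kappa_j$ are equal. Their common kernel $\Delta$ has finite index, and $\pi_{v+e_j}(\Delta)\subseteq\ker\chi\subsetneq N$ for all these $j$. This contradicts (\ref{e:generic}).

\step{Step 4: conclusion.}
Consider the $d|G|$ equations $\pi_{e_t}(\gamma)=g$, $t=1,\dots,d|G|$. In a finite quotient of $\Gamma$ through which these maps factor, each equation holds on a proportion $1/|G|$ of the elements. So some $\gamma$ satisfies $d$ of them. Let $W$ be the $d$-space spanned by the corresponding $e_t$. By (\ref{e:modN}), $\pi_v(\gamma)\in gN$ for all $v\in W$. By Step 3, some $\gamma'\in\gamma\Gamma_W$ has $\pi_v(\gamma')=g$ for all $v\in W$. This contradicts (\ref{e:bad}).
\end{proof}

\section{A saturation result for tame theories}\label{s:sat}

We return to the algebra of \ref{n:ba}. First we extend tameness from spaces to trees.

\begin{claim}\label{c:treetame}
Let $T$ be $q$-tame for all $q\in S$. For all $\vartheta(x,\bar y)$, $s$ and $d$ there is $n$ with the following property. If the members $f$ of an $(s,n)$-tree are assigned infinite formulas $\vartheta(x,\bar b_f)$, then it contains an $(s,d)$-tree on which their conjunction is infinite.
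\end{claim}

\begin{proof}
Use induction on $|s|$, and let $\alpha=\min s$. If $n$ is large enough, each $\mct_v$ contains an $(s\setminus\{\alpha\},d)$-tree with infinite conjunction. All such trees have the same size, so these conjunctions are instances of one formula, which does not depend on $n$. Apply $q_\alpha$-tameness to that formula.
\end{proof}

Next we describe a family of $\mu$ partial types over a model of size $\lambda$. Fix surjections $g_\beta:\mu\to\beta$ for $0<\beta<\lambda$. Let $T$ have rank one and let $M\models T$ have universe $\lambda$. Choose Skolem functions for $M$, a basis $J$ of its pregeometry, and for each $\beta<\lambda$ a finite $J_\beta\subseteq J$ with $\beta\in\acl(J_\beta)$. Call a countable set $w\subseteq\lambda$ \emph{closed} if it contains $0$, is closed under the Skolem functions, includes $J_\beta$ for each $\beta\in w$, and satisfies
\begin{equation}\label{e:closed}
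w\cap\beta=g_\beta[w\cap\mu]\quad\text{for all nonzero }\beta\in w.
\end{equation}
Every countable set is contained in a closed set, and the union of an increasing $\omega$-sequence of closed sets is closed. Write $\bar w$ for the increasing enumeration of $w$.

\begin{defn}\label{d:color}
A \emph{color} is a triple $\epsilon=(w_*,\rho,R)$, where $w_*\subseteq\mu$ is countable, $\rho<\omega_1$, and $R$ is a finite set of complete types $r(x,\bar y)$ over $\emptyset$ in variables $\bar y=\langle y_\nu:\nu<\rho\rangle$, such that:
\begin{enumerate}
\item[(a)] each $r\in R$ says that $x\notin\acl(\bar y)$;
\item[(b)] if $r,r'\in R$ agree on $\langle y_\nu:\nu<\sigma\rangle$, where $\sigma\leq\rho$, then they agree on these variables together with $x$.
\end{enumerate}
Let $\pp_\epsilon$ be the union of the types $r(x,\bar w)$, where $r\in R$, $w$ is closed of order type $\rho$, $w\cap\mu=w_*$, and $\bar w$ realizes the restriction of $r$ to $\bar y$.
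\end{defn}

There are $\mu$ colors, and they do not depend on $M$. We allow several types in $R$ because different members of a tree will give different information about $M$.

\begin{claim}\label{c:color}
Every finite conjunction of formulas from $\pp_\epsilon$ is infinite.
\end{claim}

\begin{proof}
Let $r_i(x,\bar w_i)$, $i\leq m$, be among the types in the union. We show by induction on $m$ that they have a common nonalgebraic extension. For $m=0$ this is (a). Let $m>0$, let $A=\bigcup_{i<m}w_i$, and let $\pp$ be a complete nonalgebraic type over $A$ extending the first $m$ of them.

By (\ref{e:closed}), each $w_i\cap w_m$ is an initial segment of both $w_i$ and $w_m$. Hence $A\cap w_m=w_i\cap w_m$ for some $i<m$. This set is an elementary submodel $M_0$ of $M$. By (b), $\pp$ and $r_m(x,\bar w_m)$ agree over $M_0$. Each of $A$, $w_m$ and $M_0$ is algebraic over its intersection with $J$, and subsets of a basis are independent over their intersection. So $A$ and $w_m$ are independent over $M_0$, and Fact \ref{f:ind} applies.
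\end{proof}

\begin{theorem}\label{t:sat}
There is an ultrafilter $\de_*$ on $\ba$, disjoint from $\mcj_S$, such that the ultrafilter built from it is good for every rank one theory which is $q$-tame for all $q\in S$.
\end{theorem}

\begin{proof}
We verify the hypothesis of Claim \ref{c:build}. Let a problem $(h,\langle\vp_i:i<\lambda\rangle)$ in $\ba_\zeta$ be given, for such a theory $T$. In the extension by $\ba_\zeta$, the formulas whose $h$-value lies in the generic filter form a complete type. Choose $\ba_\zeta$-names for a model $M\models T$ with universe $\lambda$, for tuples $\bar a_i$ in $M$ realizing this type, and for the data which define closed sets. Then
\[ \mb_u=\Big\|\bigwedge_{i\in u}\vp_i(x,\bar a_i)\text{ is infinite}\Big\|. \]
The forcing adds no countable sequences of ground model elements. So $T$ still has rank one, the colors are unchanged, and Claim \ref{c:color} holds of $M$.

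Let $\xi=\xi_\zeta$, identify the set of colors with $\mu$, and define
\[ \mb'_i=\bigcup_{\epsilon<\mu}\big(\mx_{\xi,\epsilon}\cap\|\vp_i(x,\bar a_i)\in\pp_\epsilon\|\big)\in\ba_{\zeta+1}. \]
The $\mx_{\xi,\epsilon}$ are pairwise disjoint, so this is a refinement by Claim \ref{c:color}.

It remains to prove (\ref{e:step}). Let $\ma\leq\mb_u$ be a large element of $\ba_\zeta$, and fix $s,d$. Let $n$ be given by Claim \ref{c:treetame} for $\vartheta=\bigwedge_{i\in u}\vp_i$, and take an $(s,n)$-tree $\mct$ below $\ma$. After deleting other coordinates, we may assume its members use only coordinates of $\ba_\zeta$.

We first arrange that all members of $\mct$ describe the same closed set. By Claim \ref{c:tree}(c), assume each member decides the tuples $\bar a_i$, $i\in u$. Let $w_0$ be the finite set of all ordinals which occur in these decisions. Now visit each member of the tree infinitely often. At stage $k$, extend the current member so that it forces some specified countable $w_{k+1}\supseteq w_k$ to be closed, and extend the other members by Claim \ref{c:tree}(c). Take unions, using Claim \ref{c:tree}(d). Every member of the resulting tree forces that $w=\bigcup_kw_k$ is closed. After one more round of extensions, each member $f$ also decides the type of $\bar w$ in $M$, say to be $\tau_f(\bar y)$. We continue to call the tree $\mct$. Let $\rho$ be the order type of $w$.

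Work in the ground model, in a monster model of $T$. Choose realizations $\bar c_f$ of the $\tau_f$ so that
\begin{equation}\label{e:agree}
\text{if $\tau_f,\tau_{f'}$ agree on $\langle y_\nu:\nu<\sigma\rangle$, then $\bar c_f,\bar c_{f'}$ coincide below $\sigma$.}
\end{equation}
To do so, treat the $f$ one at a time. For a new $f$, find an earlier $f'$ whose type agrees with $\tau_f$ on the longest initial segment, and extend that segment of $\bar c_{f'}$ to a realization of $\tau_f$.

Let $\bar b_f$ consist of the entries of $\bar c_f$ at the positions which, according to $f$, are occupied in $\bar w$ by $\langle\bar a_i:i\in u\rangle$. Since $\mx_f\leq\mb_u$, the formula $\vartheta(x,\bar b_f)$ is infinite. By the choice of $n$, there is an $(s,d)$-tree $\mct'\subseteq\mct$ such that the $\vartheta(x,\bar b_f)$, $f\in\mct'$, have a common solution $c$ which is not algebraic over the union of the $\bar c_f$. By (\ref{e:agree}),
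\[ \epsilon=\big(w\cap\mu,\ \rho,\ \{\tp(c,\bar c_f):f\in\mct'\}\big) \]
is a color. Each $f\in\mct'$ forces that $\vp_i(x,\bar a_i)\in\pp_\epsilon$ for all $i\in u$, as witnessed by $w$ and $\tp(c,\bar c_f)$. Therefore $\{f\cup\{(\xi,\epsilon)\}:f\in\mct'\}$ is an $(s,d)$-tree below $\ma\cap\mb'_u$. Since $s$ and $d$ were arbitrary, $\ma\cap\mb'_u$ is large.
\end{proof}

\section{Consequences for Keisler's order}

\begin{theorem}\label{t:exact}
For every nonempty set $S$ of primes there is a regular ultrafilter $\de_S$ on $(2^{\aleph_0})^+$ such that, for every rank one theory $T$,
\[ \de_S\text{ is good for }T\iff T\text{ is $q$-tame for every }q\in S. \]
In particular, $\de_S$ is good for $\tsp_p$ if and only if $p\notin S$. It is good for a pseudofinite field if and only if the characteristic is not in $S$. It is good for every rank one theory with trivial algebraic closure.
\end{theorem}

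\begin{proof}
Combine Theorem \ref{t:sat} with Lemma \ref{l:nonsat}. The examples are settled by Observation \ref{o:nottame} and Lemmas \ref{l:lintame} and \ref{l:fieldtame}.
\end{proof}

To compare these theories with the earlier examples in the other direction, we use a free algebra.

\begin{lemma}\label{l:cohen}
There is a regular ultrafilter which is good for every $\tsp_p$ and every pseudofinite field, but for no $T_f$ and no $T_{n,k}$.
\end{lemma}

\begin{proof}
Now let $\lambda=\aleph_\omega$, and let $\ba$ be the completion of the order of finite partial functions from $2^\lambda$ to $\omega$. This is the algebra $\ba^1_{2^\lambda,\aleph_0,\aleph_0}$ of \cite{MSex}. No ultrafilter built from an ultrafilter on it is good for $T_f$, by \cite[Lemma 3.2]{MSex}. None is good for $T_{k+1,k}$, by \cite[Claim 5.1]{MSinf}, which applies because $\lambda\geq\aleph_{k+1}$. By Theorem \ref{t:chain} below, the same holds for $T_{n,k}$.

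Divide the coordinates into $2^\lambda$ blocks of size $\lambda$, and let $\ba_\zeta$ be the complete subalgebra generated by the first $\zeta$ blocks. We apply Claim \ref{c:build} with $\mcj=\{0\}$. Given a problem in $\ba_\zeta$, take names for a model $M$ of size at most $\lambda$ and tuples $\bar a_i$ as in the proof of Theorem \ref{t:sat}.

In the extension by $\ba_\zeta$, the space of nonalgebraic $1$-types over $M$ is a continuous image of a profinite group of weight at most $\lambda$, namely $\Hom(M,\FF_p)$ or the group of Fact \ref{f:psf}. An infinite profinite group of weight $\kappa$ is homeomorphic to $2^\kappa$ \cite[Theorem 9.15]{HR}. By Stone duality, there is a homomorphism $\eta$ from the definable subsets of $M$ to the free Boolean algebra $\mathfrak F$ on $\lambda$ generators whose kernel consists exactly of the finite sets.

Identify the generators of $\mathfrak F$ with the elements of $\ba$ which say that a given coordinate of the $\zeta$th block has value $0$. Put
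\[ \mb'_i=\bigcup_{\mathbf e\in\mathfrak F}\big(\mathbf e\cap\|\eta(\vp_i(x,\bar a_i))=\mathbf e\|\big). \]
Then $\mb'_u$ is given by the same expression for the conjunction over $u$, and $\mb_u$ is the Boolean value of the statement that $\eta$ of this conjunction is nonzero. So $\mb'_u\leq\mb_u$. Every nonzero element of $\mathfrak F$ meets every nonzero element of $\ba_\zeta$, which gives (\ref{e:step}).
\end{proof}

\begin{theorem}\label{t:main}
For each prime $p$ let $T^p$ be $\tsp_p$ or the theory of a pseudofinite field of characteristic $p$.
\begin{enumerate}
\item If $p\neq q$, then $T^p$ and $T^q$ are incomparable.
\item $T^p$ is strictly above $\trg$. It is not below any rank one theory with trivial algebraic closure, and so not below any $T_{\mathfrak m}$.
\item $T^p$ is incomparable with every $T_f$ and every $T_{n,k}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The ultrafilter $\de_{\{p\}}$ is not good for $T^p$. It is good for $T^q$ when $q\neq p$, and for all rank one theories with trivial algebraic closure. As $T^p$ is unstable, this proves (1) and (2). Part (3) follows from (2) and Lemma \ref{l:cohen}.
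\end{proof}

\begin{cor}
For a nonempty set $S$ of primes let $\tsp_S$ be the disjoint union of the $\tsp_p$, $p\in S$. Then $\tsp_S\tlf\tsp_{S'}$ if and only if $S\subseteq S'$. Hence every finite partial order embeds into Keisler's order on $\aleph_0$-categorical simple theories in finite languages. There are also continuum many pairwise incomparable simple theories with only countably many types over the empty set.
\end{cor}

\begin{proof}
A regular ultrapower on $\lambda$ of the union consists of the ultrapowers of the summands and, if $S$ is infinite, a set of size $2^\lambda$ with no structure. So it is $\lambda^+$-saturated exactly when the ultrapower of each summand is. This gives one direction. If $q\in S\setminus S'$, then $\de_{\{q\}}$ gives the other. Each $\tsp_S$ has countably many types, and for finite $S$ it is $\aleph_0$-categorical in a finite language. For the last two assertions, use finite sets of primes and an almost disjoint family of size continuum.
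\end{proof}

\section*{Appendix: pseudofinite fields of characteristic zero}
\renewcommand{\thedefn}{A.\arabic{defn}}
\setcounter{defn}{0}

Here we show that positive characteristic is needed in Theorem \ref{t:main}(2). A subset of an ultrapower $X^*=X^\lambda/\de$ is \emph{internal} if it is an ultraproduct of subsets of $X$, and \emph{pseudofinite} if these can be taken finite. By regularity, every subset of size at most $\lambda$ lies in a pseudofinite set. If $\de$ is good for $\trg$, then any two disjoint subsets of $X^*$ of size at most $\lambda$ are separated by an internal set; see \cite[\S1]{Ucard}.

\begin{theorem}
The theory of a pseudofinite field is Keisler equivalent to $\trg$ if and only if the field has characteristic zero.
\end{theorem}

\begin{proof}
By Theorem \ref{t:main} and instability, it suffices to show that if $F$ has characteristic zero and $\de$ is good for $\trg$, then $F^*$ is $\lambda^+$-saturated. Use the notation of Fact \ref{f:psf}. For finite $B\subseteq\Omega$ and $m\geq1$, let $\Gamma_{B,m}$ be the intersection of the open normal subgroups of $\Gamma$ of index at most $m$ which are unramified outside $B\cup\{\infty\}$. By the Riemann existence theorem \cite[XIII.2.12]{SGA}, the maximal quotient $\Phi_B$ of $\Gamma$ unramified outside $B\cup\{\infty\}$ is a free profinite group on inertia generators $s_\beta$, $\beta\in B$. So the index of $\Gamma_{B,m}$ is finite and depends only on $|B|$ and $m$. We first prove:

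\smallskip
$(*)$ \emph{Cosets $\gamma_i\Gamma_{B_i,m_i}$, $i=1,\dots,k$, have a common element provided that $\gamma_j^{-1}\gamma_i\in\Gamma_{B_i\cap B_j,\min(m_i,m_j)}$ for all $i,j$.}
\smallskip

The argument is the familiar one for filling horns in a simplicial group. Work in $\Phi_B$, where $B=\bigcup_iB_i$. Let $\rho_i$ be the endomorphism which fixes $s_\beta$ for $\beta\in B_i$ and kills the other generators. These are commuting idempotents. Let $K_m$ be the intersection of the open normal subgroups of $\Phi_B$ of index at most $m$. It is preserved by each $\rho_i$. The images in $\Phi_B$ of $\Gamma_{B_i,m}$ and $\Gamma_{B_i\cap B_j,m}$ are $\rho_i^{-1}(K_m)$ and $(\rho_i\rho_j)^{-1}(K_m)$.

Assume $m_1\leq\dots\leq m_k$. Suppose $\delta$ lies in the first $i-1$ cosets, and put $\delta'=\delta\,\rho_i(\delta^{-1}\gamma_i)$. Then $\rho_i(\delta')=\rho_i(\gamma_i)$, and for $j<i$,
\[ \rho_j(\delta^{-1}\delta')=\rho_i\rho_j(\delta^{-1}\gamma_j)\cdot\rho_i\rho_j(\gamma_j^{-1}\gamma_i)\in K_{m_j}. \]
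So $\delta'$ lies in the first $i$ cosets. This proves $(*)$.

Now let $\{\vp_i(x,\bar a_i):i<\lambda\}$ be a nonalgebraic type over $F^*$. Let $C_i\subseteq\Gamma^*$ be the ultraproduct of the sets $\{\gamma:\vp_i(x,\bar a_i[t])\in\pp_\gamma\}$. The $C_i$ have the finite intersection property. We keep the notation $\Gamma_{B,m}$ for the corresponding internal subgroups of $\Gamma^*$. By Fact \ref{f:psf}, $C_i$ is a union of cosets of $\Gamma_{B_i,m_i}$ for some truly finite $B_i\subseteq\Omega^*$ and $m_i<\omega$. Extend the $C_i$ to an ultrafilter on the set $\Gamma^*$. For finite $B$ and $m<\omega$, it selects one of the finitely many cosets of $\Gamma_{B,m}$. Call this coset $E_{B,m}$, so that $E_{B_i,m_i}\subseteq C_i$.

By the separation property there is an internal set $Z$ of triples with the following property. Whenever $B\subseteq B_i$ for some $i$, $m<\omega$, and $E$ is a coset of $\Gamma_{B,m}$, we have $(B,m,E)\in Z$ if and only if $E=E_{B,m}$. Call an internal triple $(B,m,E)$, with $E$ a coset of $\Gamma_{B,m}$, \emph{accepted} if for all internal $B'\subseteq B$ and $1\leq m'\leq m$, the coset $E\Gamma_{B',m'}$ is the only coset $E'$ of $\Gamma_{B',m'}$ with $(B',m',E')\in Z$.

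The set of accepted triples is internal and contains every $(B_i,m_i,E_{B_i,m_i})$. Any two accepted triples satisfy the hypothesis of $(*)$. Apply $(*)$, by \L o\'s' theorem, to a pseudofinite set of accepted triples which contains these $\lambda$ triples. We obtain $\gamma\in\bigcap_iC_i$. Let $\langle X_i:i<\lambda\rangle$ witness regularity. At each $t$, choose a common solution in $F$ of the finitely many $\vp_i(x,\bar a_i[t])\in\pp_{\gamma[t]}$ with $t\in X_i$. This realizes the type.
\end{proof}

\section*{Appendix: the theories $T_{n,k}$ form a chain}
\renewcommand{\thedefn}{B.\arabic{defn}}
\setcounter{defn}{0}

The $T_{n,k}$ were earlier candidates for incomparable $\aleph_0$-categorical theories \cite[Question 8.3]{MSba}. Ulrich \cite{Uamal}, sharpening \cite{MSinf}, proved that $T_{k+1,k}\not\tlf T_{k'+1,k'}$ for $k<k'$. An analysis of these theories by patterns, including a comparison for fixed $k$, is in \cite[\S7]{Ucard}. We show that they are all comparable.

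\begin{theorem}\label{t:chain}
For $n>k\geq2$ and $n'>k'\geq2$, we have $T_{n,k}\tlf T_{n',k'}$ if and only if $k\geq k'$.
\end{theorem}

\begin{proof}
Fix a regular ultrafilter $\de$ on $\lambda$. Let $P(n,k)$ be the following statement.
\begin{quote}
For every set $X$, every $A\subseteq X^*$ of size at most $\lambda$ and every internal $n$-ary relation $R\supseteq A^n$, there is an internal $k$-ary relation $R'\supseteq A^k$ such that an $n$-tuple is in $R$ whenever all $k$-tuples of its entries, repetitions allowed, are in $R'$.
\end{quote}
Adding dummy variables shows that $P(n,k)$ implies $P(k+1,k)$. Clearly $P(n,m)$ and $P(m,k)$ together imply $P(n,k)$.

Also $P(k+1,k)$ implies $P(k+2,k+1)$. Given $R\supseteq A^{k+2}$, apply $P(k+1,k)$ to $A\times A$ and the relation which holds of $((x_0,y_0),\dots,(x_k,y_k))$ when $R(x_0,\dots,x_k,y_0)$. If $R''$ is the result, define $R'(x_1,\dots,x_k,y)$ to mean $R''((x_1,y),\dots,(x_k,y))$.

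It follows that $P(n,k)$ is equivalent to $P(k+1,k)$, and becomes weaker as $k$ grows. In view of Ulrich's theorem, it remains to show that $\de$ is good for $T_{n,k}$ if and only if it is good for $\trg$ and satisfies $P(n,k)$. Let $M\models T_{n,k}$.

Assume the latter two properties. A nonalgebraic type over $A\subseteq M^*$, $|A|\leq\lambda$, is given by the family $G$ of $k$-subsets of $A$ which form an edge with $x$. By separation, there is an internal family $G'$ of $k$-sets with $G'\cap[A]^k=G$. Let $R$ consist of all $n$-tuples except those which list a clique of size $n$ in $M^*$ whose $k$-subsets are all in $G'$. The type is consistent, so $A^n\subseteq R$. Take $R'$ from $P(n,k)$ and a pseudofinite $A'\supseteq A$. Let $G''$ consist of the members of $G'\cap[A']^k$ all of whose $k$-tuples are in $R'$. Then $G''\cap[A]^k=G$, and no clique of size $n$ has all its $k$-subsets in $G''$. By \L o\'s' theorem and the extension axioms, some element outside $A'$ forms an edge with exactly those $k$-subsets of $A'$ which are in $G''$. It realizes the type.

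Conversely, assume $\de$ is good for $T_{n,k}$. By instability it is good for $\trg$. We prove $P(k+1,k)$. Let $R\supseteq A^{k+1}$ be internal and $A'\supseteq A$ pseudofinite. Form an internal hypergraph with $n$ parts: the sets $A'\times\{i\}$ for $i\leq k$, and $n-k-1$ singletons, whose union we call $Y$. Call a set \emph{transversal} if it meets each part at most once. The edges are all transversal $(k+1)$-sets except the sets $\{(x_i,i):i\leq k\}$ with $(x_0,\dots,x_k)\in R$. There is no clique of size $n+1$, so we may embed this hypergraph internally in $M^*$.

The set $(A\times\{0,\dots,k\})\cup Y$ contains no clique of size $n$. By saturation, some $c$ forms an edge with each of its transversal $k$-subsets. Let $R'$ consist of the $(x_1,\dots,x_k)\in(A')^k$ such that $c$ forms an edge with every transversal $k$-subset of $(\{x_1,\dots,x_k\}\times\{0,\dots,k\})\cup Y$. Then $R'$ is internal and contains $A^k$. Suppose all $k$-tuples from $x_0,\dots,x_k$ are in $R'$ but $(x_0,\dots,x_k)\notin R$. Then $\{(x_i,i):i\leq k\}\cup Y\cup\{c\}$ is a clique of size $n+1$, which is impossible.
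\end{proof}

\begin{qst}
Is every pseudofinite field of characteristic $p$ equivalent to $\tsp_p$? Are there continuum many classes which contain $\aleph_0$-categorical theories?
\end{qst}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{The elementary theory of finite fields}, Ann. of Math. 88 (1968), 239--271.

\bibitem{CDM} Z. Chatzidakis, L. van den Dries and A. Macintyre, \emph{Definable sets over finite fields}, J. Reine Angew. Math. 427 (1992), 107--135.

\bibitem{CH} G. Cherlin and E. Hrushovski, \emph{Finite Structures with Few Types}, Princeton University Press, 2003.

\bibitem{FJ} M. Fried and M. Jarden, \emph{Field Arithmetic}, 3rd ed., Springer, 2008.

\bibitem{GLR} R. Graham, K. Leeb and B. Rothschild, \emph{Ramsey's theorem for a class of categories}, Adv. Math. 8 (1972), 417--433.

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

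\bibitem{HR} E. Hewitt and K. Ross, \emph{Abstract Harmonic Analysis I}, Springer, 1963.

\bibitem{Hr} E. Hrushovski, \emph{Pseudo-finite fields and related structures}, in: Model Theory and Applications, Quad. Mat. 11 (2002), 151--212.

\bibitem{Ke} H. J. Keisler, \emph{Ultraproducts which are not saturated}, J. Symbolic Logic 32 (1967), 23--46.

\bibitem{Ki} C. Kiefe, \emph{Sets definable over finite fields: their zeta-functions}, Trans. Amer. Math. Soc. 223 (1976), 45--59.

\bibitem{KP} B. Kim and A. Pillay, \emph{Simple theories}, Ann. Pure Appl. Logic 88 (1997), 149--164.

\bibitem{Ma} M. Malliaris, \emph{Hypergraph sequences as a tool for saturation of ultrapowers}, J. Symbolic Logic 77 (2012), 195--223.

\bibitem{MSdiv} M. Malliaris and S. Shelah, \emph{A dividing line within simple unstable theories}, Adv. Math. 249 (2013), 250--288.

\bibitem{MSopt} M. Malliaris and S. Shelah, \emph{Existence of optimal ultrafilters and the fundamental complexity of simple theories}, Adv. Math. 290 (2016), 614--681.

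\bibitem{MSinf} M. Malliaris and S. Shelah, \emph{Keisler's order has infinitely many classes}, Israel J. Math. 224 (2018), 189--230.

\bibitem{MSex} M. Malliaris and S. Shelah, \emph{An example of a new simple theory}, arXiv:1804.03254.

\bibitem{MSsep} M. Malliaris and S. Shelah, \emph{A separation theorem for simple theories}, arXiv:1810.09604.

\bibitem{MSnot} M. Malliaris and S. Shelah, \emph{Keisler's order is not simple (and simple theories may not be either)}, Adv. Math. 392 (2021); arXiv:1906.10241.

\bibitem{MSba} M. Malliaris and S. Shelah, \emph{Some simple theories from a Boolean algebra point of view}, arXiv:2108.05314.

\bibitem{MSshear} M. Malliaris and S. Shelah, \emph{Shearing in some simple rank one theories}, arXiv:2109.12642.

\bibitem{Sc} L. Scow, \emph{Characterization of NIP theories by ordered graph-indiscernibles}, Ann. Pure Appl. Logic 163 (2012), 1624--1641.

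\bibitem{Uamal} D. Ulrich, \emph{Amalgamation and Keisler's order}, arXiv:1811.09902.

\bibitem{Ucard} D. Ulrich, \emph{Cardinal characteristics of models of set theory}, arXiv:1811.05444.

\end{thebibliography}

\end{document}
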